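\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{The asphericity of a large critical\\ percolation cluster is $\frac{8281}{25993}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\mathcal C}
\newcommand{\ev}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\mup}{\mu^{\rm perc}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\maketitle

\begin{abstract}
Consider critical site percolation on the triangular lattice, and condition the cluster of the origin to have exactly $n$ sites. Let $\lambda_1\ge\lambda_2$ be the eigenvalues of its gyration tensor. We show that the asphericity $\E(\lambda_1-\lambda_2)^2/\E(\lambda_1+\lambda_2)^2$ converges to $8281/25993$. This is the case $d=91/48$ of the formula $d^2/((d+1)(d+2))$, which we prove for conformal restriction ensembles of $d$-dimensional measures. As further applications, we find that the asphericity of the self-avoiding ($SLE_{8/3}$) loop of given length is $8/35$, and that of the filled Brownian loop of given area is $1/3$.
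\end{abstract}

\section{Introduction}

The size of a large critical percolation cluster in the plane is well understood: a cluster of diameter $R$ has about $R^{91/48}$ sites \cite{LSW}. Much less is known about its shape. Although the scaling limit is invariant under rotations, each individual cluster is elongated, and the critical exponents do not obviously say by how much.

This question has a long history in the Physics literature. Family, Vicsek and Meakin \cite{FVM} observed that the anisotropy of percolation clusters persists at large sizes. The usual way of measuring it is the \emph{asphericity}, which Aronovitz and Nelson \cite{AN} and Rudnick and Gaspari \cite{RG} studied for polymers. For percolation it has been estimated by an expansion around dimension six \cite{AS} and numerically \cite{QY}. For planar self-avoiding rings there are simulations \cite{BS}. Exact values are known for Gaussian chains and rings \cite{RG,DE}. We are not aware of an exact value, even a conjectured one, for percolation clusters or self-avoiding rings in the plane.

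Here is the definition. Let $\ell$ be a non-zero finite measure on $\C$ with compact support. Write $s$ for its total mass, $b$ for its barycenter, $D$ for the diameter of its support, and $\av{h}=s^{-1}\int h(w-b)\,\ell(dw)$. The gyration tensor is the covariance matrix of $\ell/s$. If $\lambda_1\ge\lambda_2$ are its eigenvalues, and
\[
G=\av{|z|^2},\qquad Q=\av{z^2},\qquad M=\av{|z|^4},
\]
then $G=\lambda_1+\lambda_2$ is the squared radius of gyration and $|Q|=\lambda_1-\lambda_2$. The asphericity of a random measure is $\E|Q|^2/\E G^2$. It is $0$ for a disc and $1$ for a segment.

Let each site of the triangular lattice $\T=\Z+e^{i\pi/3}\Z$ be open with probability $1/2$, independently. Let $\cl$ be the open cluster of the origin, which we identify with its counting measure. Our main result is

\begin{theorem}\label{main}
\[
\lim_{n\to\infty}\frac{\E\big[(\lambda_1-\lambda_2)^2\,\big|\,|\cl|=n\big]}{\E\big[(\lambda_1+\lambda_2)^2\,\big|\,|\cl|=n\big]}=\frac{8281}{25993}=0.31858\ldots
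\]
\end{theorem}

The fraction is $91^2/(139\cdot187)$, and it comes from a general statement. In the next section we define restriction ensembles of dimension $d$. These are infinite, conformally invariant measures $\mu$ on random shapes, each shape carrying a $d$-dimensional mass. We write $\E_\mu$ for the expectation at total mass one.

\begin{theorem}\label{general}
For every restriction ensemble $\mu$ of dimension $d$,
\[
\E_\mu|Q|^2=\frac{d^2}{(d+1)(d+2)}\,\E_\mu G^2,\qquad
\E_\mu M=\frac{d(3d+4)}{(d+1)(d+2)}\,\E_\mu G^2 .
\]
\end{theorem}

In the last section we apply this to Werner's measure on self-avoiding loops \cite{W}, with its natural length, and obtain the asphericity $8/35$. This measure is the conjectured scaling limit of self-avoiding polygons. We prove nothing about lattice polygons themselves.

The difficulty is that fixing the mass destroys conformal invariance. We get around this with the idea by which Garban and Trujillo Ferreras \cite{GT} found the expected area $\pi/5$ of the filled Brownian loop. One works under an infinite measure that satisfies conformal restriction, and then recovers the fixed-size quantity from the scaling decomposition of that measure. In \cite{GT} the computation under the infinite measure rests on an explicit $SLE_{8/3}$ probability. The asphericity would call for four-point functions, but we will not need to know them. We perturb the shape by the maps $z+\eps z^2$ and $z+\eps z^3$. After the mass has been fixed, this leaves two linear relations between $\E_\mu|Q|^2$, $\E_\mu G^2$ and $\E_\mu M$, which determine their ratios.

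The closest earlier results are two predictions of conformal field theory. Cardy and Saleur \cite{CS} (see the correction in \cite{CPS}) found a linear relation between three mean square sizes of a self-avoiding walk. Cardy \cite{C} found the ratio $4\pi/5$ of mean area to mean squared radius of gyration for polygons. Both concern quantities of degree two, and neither determines the asphericity. The idea of differentiating the restriction property along vector fields appears in \cite{FW} and, for Werner's measure, in \cite{CP}. For percolation we rely on the scaling limit of cluster measures due to Camia, Conijn and Kiss \cite{CCK}, which builds on \cite{S,CN,GPS}. To condition on the exact size we use the independence of the regions inside open circuits, as van den Berg and Conijn did in \cite{BC}, together with Fourier inversion. A related use of characteristic functions for the Ising magnetization is in \cite{CGN}.

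\section{Preliminaries}\label{prelim}

Fix $d>0$. If $\phi$ is conformal (holomorphic and injective) near $\supp\ell$, let $\phi\cdot\ell$ be the image under $\phi$ of the measure $|\phi'|^d\ell$. A \emph{restriction ensemble of dimension $d$} is a measure $\mu$ on the non-zero, finite, compactly supported measures $\ell$, with the following two properties.
\begin{itemize}
\item[(R1)] $\mu$ is invariant under the maps $z\mapsto\alpha z+\beta$, $\alpha\neq0$. Moreover, if $U=(-a,a)^2$ and $\phi$ is conformal near $\overline U$, then $\ell\mapsto\phi\cdot\ell$ carries the restriction of $\mu$ to $\{\supp\ell\subset U\}$ to its restriction to $\{\supp\ell\subset\phi(U)\}$.
\item[(R2)] The set $W=\{b\in[0,1]^2,\ 1\le s\le2\}$ has positive measure, and $\int_W(1+D)^p\,d\mu<\infty$ for every $p$.
\end{itemize}

Every $\ell$ is obtained in a unique way from a centered measure of mass one, by a dilation of ratio $s^{1/d}$ followed by a translation by $b$. By uniqueness of Haar measure on the group of dilations and translations,
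\begin{equation}\label{decomp}
\mu=c_\mu\;db\;s^{-1-2/d}\,ds\;\Prob_\mu ,
\end{equation}
where $0<c_\mu<\infty$, $db$ is area measure, and $\Prob_\mu$ is a probability law on centered measures of mass one. Under $\Prob_\mu$ all moments of $D$ are finite. When $\E_\mu G^2>0$ we put
\[
\Delta(\mu)=\E_\mu|Q|^2/\E_\mu G^2 .
\]
We will also use a consequence of Fubini's theorem. If $\mu$ is $\sigma$-finite and translation invariant, $\Phi\ge0$ is translation invariant, and $g\ge0$ has integral one, then
\begin{equation}\label{palm}
\int\Phi(\ell)\,\ell(g)\,d\mu=\int_{\{b\in[0,1]^2\}}\Phi(\ell)\,s\,d\mu .
\end{equation}

We now collect the facts needed about percolation. Positive constants $c,C$ may change from line to line. We use the RSW, FKG and BK inequalities freely \cite{G}. For lattice arguments we identify $\T$ with $\Z^2$ through the basis $(1,e^{i\pi/3})$. We write $\|x\|$ for the maximum norm in these coordinates, $\Lambda_r(y)=\{x:\|x-y\|\le r\}$, $\partial\Lambda_r(y)=\{x:\|x-y\|=r\}$ and $\Lambda_r=\Lambda_r(0)$. The sign $\leftrightarrow$ means connection by an open path.

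Let $\pi(\rho)$ be the probability that $\cl$ reaches the boundary of the Euclidean square $[-\rho,\rho]^2$. It is comparable to $\Prob(0\leftrightarrow\partial\Lambda_{\lfloor\rho\rfloor})$. Put $m(\rho)=\rho^2\pi(\rho)$. By the one-arm exponent \cite{LSW} and the ratio limit theorem of \cite{GPS}, $m$ is regularly varying with index $91/48$. In particular
\begin{equation}\label{potter}
c\,(R/r)^{3/2}\le m(R)/m(r)\le(R/r)^2,\qquad 1\le r\le R,
\end{equation}
and we can choose $\rho_n$ with $m(\rho_n)/n\to1$. We also need the standard moment bound \cite{BCKS,K}
\begin{equation}\label{moments}
\E\Big[\big(\#\{x\in\Lambda_{10r}:x\leftrightarrow\partial\Lambda_r(x)\}\big)^k\Big]\le C_k\,m(r)^k .
\end{equation}

To each open cluster $\mathcal K$ associate the measure $m(\rho)^{-1}\sum_{x\in\mathcal K}\delta_{x/\rho}$. The following is proved in \cite{CCK} (Theorems 2.1--2.4 and 3.2 of the arXiv version).

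\begin{theorem}\label{cck}
Let $d=91/48$. There is a random countable collection $\mathcal L$ of finite measures, whose supports are the scaling limits of the macroscopic clusters, with the following properties.
\begin{itemize}
\item[(a)] Let $a>\delta>0$, and consider the finitely many measures above whose support lies in $[-a,a]^2$ and has $L^\infty$ diameter at least $\delta$. As $\rho\to\infty$, this family converges in law, member by member in the weak topology, to the corresponding subfamily of $\mathcal L$.
\item[(b)] The law of $\mathcal L$ is invariant under $z\mapsto\alpha z+\beta$. For $U$ and $\phi$ as in {\rm(R1)}, the map $\ell\mapsto\phi\cdot\ell$ carries the members of $\mathcal L$ supported in $U$, in law, to those supported in $\phi(U)$.
\end{itemize}
\end{theorem}

In \cite{CCK} the last statement is given for the clusters of a domain with closed boundary conditions. Those among them which stay away from the boundary are exactly the whole-plane clusters contained in the domain.

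Let $\mup$ be the intensity measure of $\mathcal L$. It satisfies (R1) by (b). We will check (R2) in the coming section.

\section{Extraction of the lattice asphericity from $\Delta(\mup)$}

The aim of this section is

\begin{lemma}\label{extraction}
The measure $\mup$ is a restriction ensemble of dimension $91/48$, and
\[
\lim_{n\to\infty}\frac{\E\big[|Q|^2\,\big|\,|\cl|=n\big]}{\E\big[G^2\,\big|\,|\cl|=n\big]}=\Delta(\mup).
\]
\end{lemma}

The proof uses the following estimate, which is established at the end of the section.

\begin{lemma}\label{decay}
For all $k,p\ge1$ there is a constant $C$ with the following property. Let $R\ge1$ be an integer, let $S$ be a set of at most $k$ sites containing $0$, and let $\ev=\{S\subset\cl,\ 0\leftrightarrow\partial\Lambda_R\}$. Then, for $0\le{\rm Re}\,\zeta\le1$ and $|{\rm Im}\,\zeta|\le\pi$,
\[
\big|\E[e^{-\zeta|\cl|};\ev]\big|\le C\,\big(1+|\zeta|m(R)\big)^{-p}\,\Prob(\ev).
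\]
\end{lemma}

\begin{proof}[Proof of lemma \ref{extraction}]
Write $\mu=\mup$, and let $\mu_n$ be the intensity measure of the collection of all measures $n^{-1}\sum_{x\in\mathcal K}\delta_{x/\rho_n}$. By RSW and BK, the number of rescaled clusters of diameter at least $\delta$ that meet a fixed disc has an exponential tail, uniformly in $n$. The probability that one of them leaves $[-a,a]^2$ tends to $0$ as $a\to\infty$, also uniformly. Hence theorem \ref{cck}(a) shows that $\mu$ is $\sigma$-finite, and that
\begin{equation}\label{conv}
\mu_n(F)\longrightarrow\mu(F)
\end{equation}
for every bounded, weakly continuous $F$ that vanishes unless $D\ge\delta$ and the support meets a fixed disc. It also shows, by Fatou's lemma, that $\mu(F)\le\liminf\mu_n(F)$ for lower semicontinuous $F\ge0$. Fix a continuous function $g\ge0$ with compact support and integral one.

Below, $x=(0,x_2,x_3,x_4)$ is a quadruple of sites and $R$ runs over the powers of two. We say that $x$ has \emph{scale} $R$ if $R\le\max_i\|x_i\|<2R$. Then
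\begin{equation}\label{four}
\sum_{x\text{ of scale }R}\Prob(x\subset\cl)\le C R^{-2}m(R)^4 .
\end{equation}
Indeed, translate $x$ by each $y\in\Lambda_R$. If the four translated points are in one cluster, they are all counted in \eqref{moments} with $r=\lceil R/2\rceil$. So $|\Lambda_R|$ times the sum is at most $Cm(R)^4$. Put $\sigma_R=m(R)/n$.

\medskip
\emph{Property} (R2). By lemma \ref{decay} with $\zeta=1/n$, together with \eqref{four} and \eqref{potter},
\begin{align*}
\mu_n\big(e^{-s}s^3\ell(g)\big)&\le C\rho_n^2n^{-4}\sum_x\E[e^{-|\cl|/n};x\subset\cl]\\
&\le C\rho_n^2n^{-4}+C\sum_R(\rho_n/R)^2\sigma_R^4(1+\sigma_R)^{-4}\le C .
\end{align*}
The same lemma with $S=\{0\}$ gives, for $N\ge4$ and every $p$,
\[
\mu_n\big(e^{-s}\ell(g);D>N\big)\le C\rho_n^2n^{-1}\,\E\big[e^{-|\cl|/n};0\leftrightarrow\partial\Lambda_{\lfloor N\rho_n/4\rfloor}\big]\le C_pN^{-p}.
\]
Since $D$ is lower semicontinuous, both bounds hold for $\mu$. By \eqref{palm} they give $\mu(W)<\infty$ and $\mu(W\cap\{D>N\})\le C_pN^{-p}$. As $\mu\ne0$, scaling gives $\mu(W)>0$. This proves (R2). The supports have positive diameter, so $\E_\mu G^2>0$.

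\medskip
\emph{Fixing the size.} Let $h$ be a continuous, translation invariant function on $\C^4$ with $|h(x)|\le(\diam x)^4$, and let $H(\ell)=\int h\,d\ell^{\otimes4}$. Let $\ell_n=n^{-1}\sum_{y\in\cl}\delta_{y/\rho_n}$. We claim that
\begin{equation}\label{local}
\rho_n^2\,\E\big[H(\ell_n);|\cl|=n\big]\longrightarrow\tfrac{\sqrt3}{2}\,c_\mu\,\E_\mu H .
\end{equation}
For a measure of mass one, the choices
\[
h=\tfrac14(x_1-x_2)^2\,\overline{(x_3-x_4)^2}\qquad\text{and}\qquad h=\tfrac14|x_1-x_2|^2|x_3-x_4|^2
\]
give $H=|Q|^2$ and $H=G^2$. So the lemma follows from \eqref{local} by taking a quotient.

Define
\[
A_n(\zeta)=\rho_n^2n^{-4}\sum_xh(x/\rho_n)\,\E[e^{-\zeta|\cl|/n};x\subset\cl],\qquad{\rm Re}\,\zeta=1 .
\]
Given $\cl$ up to translation, the origin is a uniform point of $\cl$. Therefore
\[
\sum_xh(x/\rho_n)\Prob(x\subset\cl,|\cl|=n)=n^3\,\E[H(\ell_n);|\cl|=n],
\]
and Fourier inversion on $\Z$ gives
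\begin{equation}\label{inversion}
\rho_n^2\,\E\big[H(\ell_n);|\cl|=n\big]=\frac1{2\pi}\int_{-\pi n}^{\pi n}e^{1+iu}A_n(1+iu)\,du .
\end{equation}
By lemma \ref{decay} with $p=7$ and \eqref{four}, the quadruples of scale $R$ contribute at most
\begin{equation}\label{scale}
C(R/\rho_n)^2\,\sigma_R^4\,\big(1+|1+iu|\,\sigma_R\big)^{-7}
\end{equation}
to $|A_n(1+iu)|$, for $|u|\le\pi n$. The integral of \eqref{scale} in $u$ is at most
\[
C(R/\rho_n)^2\sigma_R^3(1+\sigma_R)^{-5}\le C\min(R/\rho_n,\ \rho_n/R),
\]
by \eqref{potter}. Multiply $h$ by a continuous cutoff in $\diam x$, equal to $1$ on $[2\delta,1/\delta]$ and to $0$ outside $[\delta,2/\delta]$. This changes the left side of \eqref{local} by $O(\delta)$, uniformly in $n$. It changes the right side by $o(1)$ as $\delta\to0$, because $\E_\mu D^4<\infty$. So we may assume that $h$ has been cut off in this way.

Now only boundedly many scales contribute, all comparable to $\rho_n$, and \eqref{scale} gives $|A_n(1+iu)|\le C_\delta(1+|u|)^{-7}$. Apply \eqref{conv} to
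\[
F(\ell)=e^{-\zeta s}\int g(x_1)h(x_1,\dots,x_4)\,d\ell^{\otimes4}.
\]
We have $\mu_n(F)=\rho_n^{-2}\sum_{y\in\T}g(y/\rho_n)\,A_n(\zeta)$, and $\T$ has $2/\sqrt3$ sites per unit area. So, by \eqref{decomp},
\[
A_n(\zeta)\longrightarrow\tfrac{\sqrt3}{2}\,c_\mu\int_0^\infty e^{-\zeta s}f(s)\,ds,\qquad
f(s)=s^{3-2/d}\,\E_\mu\!\int h(s^{1/d}x)\,\ell^{\otimes4}(dx).
\]
The function $e^{-s}f(s)1_{\{s>0\}}$ is continuous and integrable. Its Fourier transform is integrable, by the bound on $A_n$. Dominated convergence in \eqref{inversion} and Fourier inversion on $\R$ give the limit $\frac{\sqrt3}{2}c_\mu f(1)$, which is \eqref{local}.
\end{proof}

It remains to prove the estimate. We show that a large cluster contains many small circuits, and that the mass inside each of them fluctuates independently of the others.

\begin{proof}[Proof of lemma \ref{decay}]
Let $r\ge10$ be an integer. For $y\in10r\Z^2$, let $\gamma_y$ be the outermost open circuit surrounding $y$ in $\Lambda_{4r}(y)\setminus\Lambda_{2r}(y)$, if there is one. Let $X_y$ be the number of sites strictly inside $\gamma_y$ that are joined to it by an open path. Given $\gamma_y=\gamma$, the sites strictly inside $\gamma$ are still independent and open with probability $1/2$. We write $\Prob_\gamma$ and $\E_\gamma$ for this conditional law. Call $\gamma$ \emph{good} if $\E_\gamma X_y^3\le Km(r)^3$, where $K$ will be fixed in step 1. Each site counted by $X_y$ has an open arm of length $r$, so \eqref{moments} and Markov's inequality give
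\begin{equation}\label{bad}
\Prob(\gamma_y\text{ exists and is not good})\le C/K .
\end{equation}

\medskip
\emph{Step 1: there are many good circuits in $\cl$.} In this step $R/r$ is assumed to exceed a large constant. Let $w=\lfloor R/(10k)\rfloor$. Among the $k$ disjoint annuli $\Lambda_{a+5w}\setminus\Lambda_a$, with $a=\lfloor R/2\rfloor+5iw$ and $0\le i<k$, choose one that contains no point of $S$. Put $\A=\Lambda_{a+4w}\setminus\Lambda_{a+w}$. From now on we consider only those $y$ for which $\Lambda_{4r}(y)\subset\A$. Let $\N$ be the number of $y$ such that $\gamma_y$ is good and $\gamma_y\subset\cl$. We show that, for a suitable $K$ independent of $r$,
\begin{equation}\label{many}
\Prob\big(\ev,\ \N<cR/r\big)\le Ce^{-cR/r}\,\Prob(\ev).
\end{equation}

On $\ev$, the cluster $\cl$ contains a crossing in the short direction of the rectangle $[-a-3w,a+3w]\times[a+2w,a+3w]$, or of one of the three analogous rectangles on the other sides. Let $\B$ be the event that one of these rectangles has such an open crossing which is joined, inside $\A$, to fewer than $c_1w/r$ good circuits. This event depends only on the sites of $\A$, and it contains $\ev\cap\{\N<c_1w/r\}$. To bound its probability it is enough to treat the top rectangle.

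Let $\Gamma_1$ be its leftmost open vertical crossing, and let $\Gamma_{i+1}$ be the leftmost one strictly to the right of $\Gamma_i$. Every open crossing meets some $\Gamma_i$. By RSW and BK, $\Gamma_i$ exists with probability at most $(1-c)^i$. Condition on $\Gamma_i=\Gamma$. The sites of the strip $\Z\times[a+2w,a+3w]$ that lie to the right of $\Gamma$ are unaffected by this conditioning. Resample all the other sites, to get an auxiliary configuration with the law of critical percolation.

Take a height $t\in70r\Z$ with $a+2w+30r<t<a+3w-30r$. There are at least $w/(100r)$ such heights. Let $u=(u_1,u_2)$ be a rightmost site of $\Gamma$ among those with $|u_2-t|\le5r$. The half-strip $(u_1,\infty)\times[t-5r,t+5r]$ lies to the right of $\Gamma$. Choose $y=(y_1,t)\in10r\Z^2$ with $u_1+5r<y_1\le u_1+15r$, so that $\Lambda_{4r}(y)$ lies in this half-strip. Consider the following events in the auxiliary configuration:
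\begin{itemize}
\item there is an open circuit surrounding $u$ in $\Lambda_{25r}(u)\setminus\Lambda_{20r}(u)$;
\item there is an open horizontal crossing of $[y_1,u_1+25r]\times[t-r,t+r]$;
\item $\gamma_y$ exists.
\end{itemize}
By RSW and FKG, all three hold with probability at least some constant $2c_2$. Fix $K$ so that the bound in \eqref{bad} is at most $c_2$. Then, with probability at least $c_2$, all three hold and $\gamma_y$ is good.

In that case the horizontal crossing meets both circuits. The large circuit lies in the strip and meets $\Gamma$. Following it from the horizontal crossing until its first visit to $\Gamma$, we use only sites to the right of $\Gamma$. Hence $\gamma_y$ is a good circuit joined to $\Gamma$ inside $\A$ in the original configuration.

The boxes $\Lambda_{25r}(u)$ for different heights are disjoint, so these trials are independent. For $c_1=c_2/200$, the probability of fewer than $c_1w/r$ successes is at most $e^{-cw/r}$. Summing over $i$ and over the four rectangles gives $\Prob(\B)\le Ce^{-cR/r}$.

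Let $\ev'$ be the event that, without using the sites of $\A$, each point of $S\cap\Lambda_a$ is joined to $\partial\Lambda_{a+w}$ and each other point of $S$ is joined to $\partial\Lambda_{a+4w+1}$. It is increasing, contains $\ev$, and is independent of $\B$. Suppose that $\ev'$ holds, that there are open circuits around the origin in $\Lambda_{a+w}\setminus\Lambda_a$ and in $\Lambda_{a+5w}\setminus\Lambda_{a+4w}$, and that $\Lambda_a\leftrightarrow\partial\Lambda_R$. Then $\ev$ holds. So RSW and FKG give $\Prob(\ev)\ge c\,\Prob(\ev')$, and
\[
\Prob(\ev\cap\B)\le\Prob(\ev')\Prob(\B)\le Ce^{-cR/r}\,\Prob(\ev).
\]
This proves \eqref{many}.

\medskip
\emph{Step 2: the contribution of one good circuit.} We may assume $\zeta\ne0$. We show that $r$ can be chosen so that
\begin{equation}\label{one}
|\zeta|m(r)\le C\qquad\text{and}\qquad\big|\E_\gamma e^{-\zeta X}\big|\le1-c\quad\text{for all good }\gamma,
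\end{equation}
where $X=X_y$.

Let $J$ be the event $\Lambda_r(y)\leftrightarrow\partial\Lambda_{2r}(y)$. By RSW, $\Prob_\gamma(J)\le1-c$. By FKG, each event $\{x\leftrightarrow\gamma\}$ is non-negatively correlated with $J$. For $x\in\Lambda_r(y)$ this event is contained in $J$, and its probability is at least $\Prob(x\leftrightarrow\partial\Lambda_{5r}(x))\ge c\pi(r)$. Hence ${\rm Cov}_\gamma(X,1_J)\ge c\,m(r)$, and so ${\rm Var}_\gamma X\ge c_3m(r)^2$.

Let $X'$ be an independent copy of $X$, and put $\alpha=(X+X')\,{\rm Re}\,\zeta$ and $\beta=(X-X')\,{\rm Im}\,\zeta$. Then $|\E_\gamma e^{-\zeta X}|^2=\E_\gamma[e^{-\alpha}\cos\beta]$. If $|\zeta|(X+X')\le1$, then
\[
1-e^{-\alpha}\cos\beta\ge\tfrac18(\alpha^2+\beta^2)\ge\tfrac18|\zeta|^2(X-X')^2 .
\]
Otherwise $(X-X')^2\le|\zeta|(X+X')^3$. So, for good $\gamma$,
\[
1-|\E_\gamma e^{-\zeta X}|^2\ge\tfrac18|\zeta|^2m(r)^2\big(2c_3-8K|\zeta|m(r)\big).
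\]
Let $c_0=c_3/(8K)$. If $|\zeta|m(10)\le c_0$, take the largest $r$ of the form $10\cdot2^j$ with $|\zeta|m(r)\le c_0$. Then $|\zeta|m(r)\ge c_0/4$ by \eqref{potter}, and \eqref{one} follows.

If $|\zeta|m(10)>c_0$, take $r=10$. Consider the configuration in which all sites inside $\gamma$ are open, and the one in which only $y$ is closed. Each has probability at least $q=2^{-|\Lambda_{40}|}$, and their values of $X$ differ by one. Thus $|\E_\gamma e^{-\zeta X}|\le1-2q+q|1+e^{-\zeta}|$. This is at most $1-c$, since $\zeta$ stays in a compact subset of $\{{\rm Re}\,\zeta\ge0\}\setminus2\pi i\Z$.

\medskip
\emph{Step 3: conclusion.} Take $r$ as in step 2, and suppose that $R/r$ is large. Condition on the circuits $\gamma_y$ and on all sites that are not strictly inside one of them. An open path passing through the inside of a circuit can be rerouted along that circuit. So the conditioning determines $\ev$, the set of circuits contained in $\cl$, and the number $Y$ of sites of $\cl$ that are not strictly inside any circuit. We have $|\cl|=Y+\sum_{\gamma_y\subset\cl}X_y$, and the $X_y$ are conditionally independent. By \eqref{one} and \eqref{many},
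\[
\big|\E[e^{-\zeta|\cl|};\ev]\big|\le\E[(1-c)^{\N};\ev]\le Ce^{-cR/r}\,\Prob(\ev).
\]
The bound between the two outer terms is trivial when $R/r$ is bounded. Finally $1+|\zeta|m(R)\le C(1+R/r)^2$ by \eqref{one} and \eqref{potter}, and the lemma follows.
\end{proof}

\section{Computation of $\Delta(\mu)$, and proof of theorems \ref{main} and \ref{general}}

In this section $\mu$ is any restriction ensemble of dimension $d$. For a polynomial $v$ and a small complex $\eps$, let $\phi_\eps(z)=z+\eps v(z)$. For a function $F$ of $\ell$, put
\[
\delta_vF(\ell)=\frac{\partial}{\partial\eps}F(\phi_\eps\cdot\ell)\Big|_{\eps=0},
\]
where $\partial/\partial\eps$ is the holomorphic (Wirtinger) derivative. Since $|1+\eps v'|^d=1+\frac d2(\eps v'+\overline{\eps v'})+O(|\eps|^2)$, we have
\[
\delta_v\!\int h\,d\ell=\int\big(v\,\partial h+\tfrac d2v'h\big)\,d\ell
\]
for smooth $h$. It follows that
\begin{equation}\label{var1}
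\begin{gathered}
\delta_vs=\tfrac d2\,s\,\av{v'(b+z)},\qquad
\delta_v\bar b=\tfrac d2\av{\bar z\,v'(b+z)},\\
\delta_vb=\av{v(b+z)+\tfrac d2\,z\,v'(b+z)},
\end{gathered}
\end{equation}
and, for a centered moment $\Psi=\av{z^k\bar z^l}$,
\begin{equation}\label{var2}
\begin{split}
\delta_v\Psi={}&k\av{v(b+z)z^{k-1}\bar z^l}+\tfrac d2\av{v'(b+z)z^k\bar z^l}-\tfrac d2\av{v'(b+z)}\Psi\\
&-k\av{z^{k-1}\bar z^l}\,\delta_vb-l\av{z^k\bar z^{l-1}}\,\delta_v\bar b .
\end{split}
\end{equation}
Terms with a factor $k=0$ or $l=0$ are omitted. The next lemma is what remains of conformal restriction once the barycenter and the mass have been fixed.

\begin{lemma}\label{ward}
Let $v(z)=z^{j+1}$ and $\Psi=\av{z^k\bar z^l}$, with $j\ge1$ and $j+k+l=4$. Then
\[
\E_\mu[\delta_v\Psi]=\E_\mu\Big[\Psi\,\big\langle2v'(z)+\tfrac d2\,z\,v''(z)\big\rangle\Big].
\]
\end{lemma}

\begin{proof}
Let $g$ be a smooth radial function of integral one supported in the unit disc. Let $f\ge0$ be smooth, non-zero and compactly supported in $(0,\infty)$. Put $F=g(b)f(s)\Psi$. We first show that
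\begin{equation}\label{zero}
\int\delta_vF\,d\mu=0 .
\end{equation}
The map $\phi_\eps$ is not injective on $\C$, so a cutoff is needed. Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\chi_N(\ell)=\chi(D/N)$. The function $F\chi_N$ vanishes unless $\supp\ell$ lies in the disc $\{|z|\le2N+1\}$. Let $U=(-2N-2,2N+2)^2$. For small $\eps$, the map $\phi_\eps$ is conformal near $\overline U$, and $\phi_\eps(U)$ contains that disc. By (R1),
\[
\int_{\{\supp\ell\subset U\}}\big[(F\chi_N)(\phi_\eps\cdot\ell)-(F\chi_N)(\ell)\big]\,d\mu=0 .
\]
Split the integrand as
\[
\big[F(\phi_\eps\cdot\ell)-F(\ell)\big]\chi_N(\phi_\eps\cdot\ell)+F(\ell)\big[\chi_N(\phi_\eps\cdot\ell)-\chi_N(\ell)\big].
\]
For fixed $N$, the first term is uniformly $O(|\eps|)$. It vanishes unless $s$ lies in a fixed compact subset of $(0,\infty)$, hence outside a set of finite measure, by \eqref{decomp}. When $F(\ell)\ne0$ we have $|b|\le1$, so $\phi_\eps$ changes $D$ by at most $C|\eps|(1+D)^{j+1}$. The second term is therefore at most $C|\eps||F|(1+D)^{j+1}/N$, with $C$ independent of $N$. Divide by $|\eps|$ and let $\eps\to0$ along the real and imaginary axes. We get
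\[
\Big|\int\chi_N\,\delta_vF\,d\mu\Big|\le\frac CN\int|F|(1+D)^{j+1}d\mu .
\]
By (R2), the integral on the right is finite and $\delta_vF$ is integrable. Letting $N\to\infty$ proves \eqref{zero}.

Now
\[
\delta_vF=gf\,\delta_v\Psi+gf'\,\Psi\,\delta_vs+f\,\Psi\,(\partial g\;\delta_vb+\bar\partial g\;\delta_v\bar b).
\]
We integrate this using \eqref{decomp}, first in $b$. For a fixed centered measure, the expressions \eqref{var1} and \eqref{var2} are polynomials in $b$ that do not involve $\bar b$. For such a polynomial $P$,
\[
\int gP\,db=P(0),\qquad\int P\,\partial g\,db=-P'(0),\qquad\int P\,\bar\partial g\,db=0 .
\]
So the integral over $b$ equals
\[
f(s)\,\delta_v\Psi+\tfrac d2\,sf'(s)\,\Psi\av{v'}-f(s)\,\Psi\av{v'+\tfrac d2zv''},
\]
evaluated at the centered measure. Each of $\delta_v\Psi$, $\Psi\av{v'}$ and $\Psi\av{zv''}$ is homogeneous of degree four under dilations. Its expectation at mass $s$ is thus $s^{4/d}$ times its expectation at mass one. Since
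\[
\frac d2\int_0^\infty s^{2/d}f'(s)\,ds=-\int_0^\infty s^{2/d-1}f(s)\,ds\neq0,
\]
equation \eqref{zero} becomes
\[
\E_\mu\big[\delta_v\Psi-\Psi\av{v'}-\Psi\av{v'+\tfrac d2zv''}\big]=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of theorems \ref{general} and \ref{main}]
Under $\Prob_\mu$ we have $b=0$ and $\av z=0$.

First take $v=z^2$ and $\Psi=\av{z\bar z^2}$. Then $\av{v'}=\av{zv''}=0$. By \eqref{var1}, $\delta_vb=(d+1)Q$ and $\delta_v\bar b=dG$. By \eqref{var2},
\[
\delta_v\Psi=(d+1)M-(d+1)|Q|^2-2d\,G^2 .
\]
Lemma \ref{ward} gives
\begin{equation}\label{first}
\E_\mu\big[M-|Q|^2\big]=\frac{2d}{d+1}\,\E_\mu G^2 .
\end{equation}

Next take $v=z^3$ and $\Psi=\av{\bar z^2}=\overline Q$. Then $\av{v'}=3Q$, $\av{zv''}=6Q$ and $\delta_v\Psi=\frac{3d}2(M-|Q|^2)$. Lemma \ref{ward} gives
\begin{equation}\label{second}
\E_\mu\big[M-|Q|^2\big]=\frac{2(d+2)}{d}\,\E_\mu|Q|^2 .
\end{equation}

Comparing \eqref{first} with \eqref{second} gives the first formula of theorem \ref{general}. Substituting it in \eqref{second} gives the second. For $d=91/48$ we get $\Delta(\mup)=91^2/(139\cdot187)$, and theorem \ref{main} follows from lemma \ref{extraction}.
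\end{proof}

{\bf Remark :} The two formulas can be checked on the occupation measure of a Brownian loop of duration one, where $d=2$. The centered loop is $\sum_{k\ne0}\xi_ke^{2\pi ikt}$, with independent complex Gaussian coefficients of variance $1/(2\pi^2k^2)$. These variances sum to $1/6$ and their squares sum to $1/180$. Hence
\[
\E G^2=\tfrac1{36}+\tfrac1{180}=\tfrac1{30},\qquad\E|Q|^2=\tfrac1{90},\qquad\E M=\tfrac1{18}.
\]
The ratios are $1/3$ and $5/3$, as in theorem \ref{general}. The first is the classical value for Gaussian rings \cite{DE}.

\section{The asphericity of the self-avoiding loop and of the filled Brownian loop}

Let $\mu^{\rm sle}$ be the $SLE_{8/3}$ loop measure of Zhan \cite{Z1}, which is a multiple of Werner's measure \cite{W}. We identify each loop with its $4/3$-dimensional Minkowski content measure, that is, its natural length. Let $\mu^{\rm hull}$ be the image of the Brownian loop measure \cite{LW} under the map that sends a loop to Lebesgue measure on its hull. The hull is the complement of the unbounded component of the complement of the loop.

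\begin{theorem}\label{loops}
The measures $\mu^{\rm sle}$ and $\mu^{\rm hull}$ are restriction ensembles of dimensions $4/3$ and $2$. Consequently
\[
\Delta(\mu^{\rm sle})=\frac8{35},\qquad\Delta(\mu^{\rm hull})=\frac13 .
\]
\end{theorem}

{\bf Remark :} Theorem \ref{general} concerns the ratio of two expectations. Our method does not give the expectation of the ratio $|Q|^2/G^2$, which has also been studied numerically.

\begin{proof}
Property (R1) for $\mu^{\rm sle}$ follows from conformal restriction \cite{W} and the conformal covariance of Minkowski content \cite[Lemma 2.6]{Z1}. For (R2) we use theorem \ref{zhan} below. Part (a) and \eqref{palm} give $0<\mu^{\rm sle}(W)<\infty$.

For $x,y$ on the loop, let $\lambda=\lambda(x,y)$ be the length of the shorter arc between them. We first show that $\lambda(0,1)$ has all negative moments under $\nu_{0,1}$. This law is the image of the law of $\eta$ under $z\mapsto1/(1+z)$, whose derivative has modulus at least $1/4$ on the unit disc. So the two arcs have lengths at least $4^{-4/3}T_\pm$, where $T_\pm$ is the Lebesgue measure of $\{t>0:|\eta(\pm t)|\le1\}$. If $T_\pm<\eps$, then $|\eta(\pm t)|>1$ on at least half of $(0,2\eps)$. By part (c) and Markov's inequality, for every $q>0$,
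\[
\Prob(T_\pm<\eps)\le2\sup_{0<t\le2\eps}\Prob(|\eta(t)|>1)\le2(2\eps)^{3q/4}\,\E|\eta(1)|^q .
\]
This proves the assertion.

Let $p\ge4$. The Garsia--Rodemich--Rumsey inequality \cite{GRR}, applied to the loop parametrized by its length, gives
\[
D^p\le C_p\,s\iint\frac{|x-y|^p}{\lambda(x,y)^3}\,\ell(dx)\,\ell(dy).
\]
On $W$ we have $s\le2$ and $\lambda\le1$. So \eqref{palm}, part (b) and scaling yield
\begin{align*}
\int_WD^p\,d\mu^{\rm sle}&\le C\int_\C|y|^{p-4/3}\,\nu_{0,y}\big[\lambda^{-3};\lambda\le1\big]\,dy\\
&=C\int_\C|y|^{p-16/3}\,\nu_{0,1}\big[\lambda^{-3};\lambda\le|y|^{-4/3}\big]\,dy .
\end{align*}
The integral converges at $0$ because $p-16/3>-2$. It converges at infinity because $\lambda$ has all negative moments. This proves (R2) for $\mu^{\rm sle}$.

We turn to $\mu^{\rm hull}$. The hull is the closure of a Jordan domain \cite{W}, so it is the support of $\ell$. A loop lies in a Jordan domain if and only if its hull does, and a conformal map of that domain sends hulls to hulls. So (R1) follows from the conformal invariance and restriction property of the Brownian loop measure \cite{LW}.

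Per unit area, that measure is $\int_0^\infty(2\pi t^2)^{-1}\Prob_t\,dt$, where $\Prob_t$ is the law of a planar Brownian bridge of duration $t$. Since $s\le\pi D^2$, we have $\Prob_t(s\ge1)\le\min(1,Ct^2)$, and hence $0<\mu^{\rm hull}(W)<\infty$. The first half of the bridge has density at most $2$ with respect to Brownian motion. The unit time pieces of a Brownian motion have independent increments, and each surrounds an area larger than $2$ with positive probability. Therefore $\Prob_t(s\le2)\le Ce^{-ct}$. By the Cauchy--Schwarz inequality, for $p>2$,
\[
\int_WD^p\,d\mu^{\rm hull}\le C\int_0^\infty t^{p/2-2}e^{-ct/2}\,dt<\infty .
\]
This proves (R2). The two values now follow from theorem \ref{general}.
\end{proof}

Here are the facts about $SLE_{8/3}$ that were used. Parts (a) and (b) come from Theorem 1.1 and Section 4 of \cite{Z1}. Part (c) is Proposition 1.1 and Lemma 1.7 of \cite{Z2}.

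\begin{theorem}\label{zhan}
Let $\nu_{x,y}$ be the law of two-sided whole-plane $SLE_{8/3}$ through $x$ and $y$. This family of laws on loops is M\"obius invariant. Almost every loop can be parametrized by its Minkowski content measure $\ell$, and the following hold.
\begin{itemize}
\item[(a)] $\mu^{\rm sle}(d\gamma)\,\ell(dx)=dx\;\mu^1_x(d\gamma)$, where $\mu^1_x$ is the translate by $x$ of a non-zero measure $\mu^1_0$ such that $\mu^1_0(s>r)<\infty$ for all $r>0$.
\item[(b)] $\mu^{\rm sle}(d\gamma)\,\ell(dx)\,\ell(dy)=|x-y|^{-4/3}\,dx\,dy\;\nu_{x,y}(d\gamma)$.
\item[(c)] A curve $(\eta(t))_{t\in\R}$ with law $\nu_{\infty,0}$, parametrized by Minkowski content with $\eta(0)=0$, is self-similar of index $3/4$ and has stationary increments. Moreover $\E|\eta(1)|^q<\infty$ for all $q>0$.
\end{itemize}
\end{theorem}

\end{document}
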